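\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4,amsmath,amssymb}
\title{Ample divisors, integral points over function fields and entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ddc}{dd^c}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}

\maketitle

{\bf Abstract:} Let $K$ be the function field of a curve in characteristic
zero. Remove $r$ ample divisors from a projective variety over $K$, at most $m$
of which pass through any point. We prove that if $r>2\delta m$, the
$S$-integral points of degree at most $\delta$ have bounded height. This is
Levin's conjecture for ample divisors over function fields, and the bound is
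sharp. It follows from an approximation inequality for arbitrary effective
divisors, which has no exceptional set. We also prove a sharp Picard theorem
for entire curves of regular growth.

\section{Introduction}

Let $B$ be a smooth connected projective curve over an algebraically closed
field $k$ of characteristic zero. Put $K=k(B)$, let $S\subset B(k)$ be finite,
and write $O_S$ for the ring of regular functions on $B-S$. Given polynomial
equations
$$F_1(x_1,\ldots,x_N)=\cdots=F_l(x_1,\ldots,x_N)=0$$
with coefficients in $K$, we ask whether the solutions in $O_S^N$ have poles of
bounded order. We ask the same for solutions which are integral over $O_S$ and
lie in varying extensions of $K$ of bounded degree. Equations with constant
coefficients can have infinitely many constant solutions, so bounded height
plays here the role of finiteness in Siegel's theorem.

Geometrically, we have a projective variety $X$ over $K$, effective divisors
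$D_1,\ldots,D_r$ on it, and the open set $Y=X-(D_1\cup\cdots\cup D_r)$. Levin
\cite[\S5]{Lev} predicted how many ample divisors must be removed, in
accordance with the conjectures of Lang and Vojta. He worked over number
fields. Over $K$ his prediction reads as follows.

{\bf Conjecture (Levin, function field case):} Suppose that the $D_j$ are ample
and that at most $m$ of them pass through any point. If $r>2\delta m$, every
$S$-integral set of points of degree at most $\delta$ on $Y$ has bounded
height.

We prove this, under a weaker hypothesis on the position of the divisors. The
definitions are in Section 2.

{\bf Theorem 1.1:} {\it Let $X$ be a projective variety over $K$, let
$\delta\ge1$, and let $D_1,\ldots,D_r$ be effective ample divisors on $X$.
Suppose that no set of at most $2\delta$ points of $X(\bar K)$ meets every
$D_j$. Then every $S$-integral set of points of degree at most $\delta$ on
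$X-(D_1\cup\cdots\cup D_r)$ has bounded height. In particular the conjecture
above is true.}

The pair $(X,\sum D_j)$ need not be isotrivial, the singularities are
arbitrary, and the divisors may share components. No relation between their
numerical classes is assumed.

Here are the earlier bounds, for $\delta=1$. They are stated over number
fields and rest on the unit equation or the subspace theorem, which are also
available over $K$ (see \cite{Wan} and \cite{RTW}). The unit equation gives
finiteness for $r>m(\varrho+1)$, where $\varrho$ is the rank of the classes of
the $D_j$ (Vojta, Noguchi--Winkelmann; see \cite{NW}). This is the conjectured
bound only if $\varrho=1$. Extending the method of Corvaja and Zannier
\cite{CZ}, Levin \cite{Lev} removed the dependence on $\varrho$ under the
condition $r>2m\dim X$. For divisors in general position in dimension $d$ he
thus needs $2d^2+1$ divisors, whereas Theorem 1.1 needs $2d+1$. Autissier
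\cite{Aut} showed that $2d$ properly intersecting ample divisors suffice
outside a proper closed subset, for $d\ge2$. That result does not control the
exceptional subset, on which the divisors need no longer intersect properly.

Theorem 1.1 comes from the following inequality, in which the divisors have no
positivity at all.

{\bf Theorem 1.2:} {\it Let $X$ be a projective variety over $K$ and let
$\delta\ge1$. Let $D_1,\ldots,D_r$ be effective divisors, $L$ a
$\mathbb{Q}$-divisor and $A$ an ample divisor on $X$. Suppose that
$L-\sum_{j\in J}D_j$ is nef for every $J\subset\{1,\ldots,r\}$ such that some
set of at most $2\delta$ points of $X(\bar K)$ meets every $D_j$, $j\in J$.
Then for every $\varepsilon>0$ we have
$$\sum_{j=1}^r m_S(D_j,P)\le h_L(P)+\varepsilon h_A(P)+O(1)$$
for all $P\in X(\bar K)$ of degree at most $\delta$ outside
$D_1\cup\cdots\cup D_r$.}

For $X=\PP^1$ this gives the theorems of Roth and Wirsing over $K$. If
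$\delta=1$, the $D_j$ are linearly equivalent to $A$ and at most $m$ of them
meet, it gives the coefficient $2m$ found by Eremenko and Sodin \cite{ES} for
entire curves. For that situation see also Ru and Z.~Wang \cite{RW}, who
recently obtained Nochka's coefficient for divisors in subgeneral position. The
point of Theorem 1.2 is that the classes of the $D_j$ may be independent, and
that $L$ only has to dominate certain of their sums.

We work over $\C$ and regard Weil functions as functions on the Riemann surface
$B$. After division by the height they converge to differences of subharmonic
functions, and the inequality becomes a pointwise inequality between measures
on $B$. The use of such limits, and the principle that a typical point of the
limiting measure has only two sides, are due to Eremenko and Sodin \cite{ES}
(see also \cite{Ere}). We prove the form that we need, Proposition 3.1, by a
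blow-up argument. Blow-ups were used for a related question on harmonic measure
by Tolsa and Volberg \cite{TV}. Distributing a height over the base curve is
the idea of the partial heights of Xie and Yuan \cite{XY}.

The difficulty specific to function fields is that the height may concentrate
at the bad fibres. Noguchi's approach to Mordell's conjecture \cite{Nog} deals
with those fibres by assuming a hyperbolic embedding along them. We make no
assumption there. We show that a bad point of $B$ also has two sides: the place
itself, and the rest of the curve.

Levin also conjectured that an entire curve omitting $r>2m$ divisors of
positive Iitaka dimension is not Zariski dense. We prove this for curves of
regular growth.

{\bf Theorem 1.3:} {\it Let $X$ be a complex projective variety. Let
$D_1,\ldots,D_r$ be effective divisors, at most $m$ of which pass through any
point, with $r>2m$. For each $j$ let $\varphi_j$ be a nonconstant regular
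function on $X-D_j$. Let $f:\C\to X-(D_1\cup\cdots\cup D_r)$ be holomorphic,
and suppose that each $\varphi_j\circ f$ is constant or of regular growth. Then
some $\varphi_j\circ f$ is constant. In particular $f$ is not Zariski dense.}

These results have limits. The bounds in Theorems 1.1 and 1.2 are ineffective
and depend on $S$, and their proof does not apply to number fields. We cannot
remove the growth hypothesis from Theorem 1.3, so it is only a special case of
the conjecture on entire curves. In dimension two much more is now known: see
Guo, Hou and Xie \cite{GHX}, who also discuss recent work of OpenAI on Vojta's
conjecture. None of that work is used here.

\section{Definitions and statements}

\subsection{Heights}

{\bf Conventions:} Varieties are integral and divisors are Cartier. The degree
of $P\in X(\bar K)$ is $[K(P):K]$. For $J\subset\{1,\ldots,r\}$ we put
$D_J=\sum_{j\in J}D_j$.

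A {\bf model} of $X$ is a projective variety $\cX$ over $k$ with a morphism to
$B$ whose generic fibre is $X$. Finitely many line bundles, effective divisors
and morphisms from $X$ to projective spaces extend to a common model: one takes
closures of graphs and blows up the closures of the divisors. A point $P$ of
degree $e$ defines a smooth projective curve $C$, a covering $\pi:C\to B$ of
degree $e$, and a $B$-morphism $\sigma:C\to\cX$.

{\bf Definition:} Let $\cL$ extend $L$, and let the effective divisor $\cD$
extend $D$. For $P\notin D$ and $s\in B(k)$ put
$$h_L(P)=\frac1e\deg\sigma^*\cL,\qquad
\lambda_{D,s}(P)=\frac1e\sum_{\pi(c)=s}\ord_c\sigma^*\cD,$$
$$m_S(D,P)=\sum_{s\in S}\lambda_{D,s}(P),\qquad
N_S(D,P)=\sum_{s\notin S}\lambda_{D,s}(P).$$

Heights extend to $\mathbb{Q}$-divisors by linearity. Other choices of models
change $h_L$, $m_S$ and $N_S$ by bounded amounts. We have
$h_D=m_S(D,\cdot)+N_S(D,\cdot)$. If $A$ is ample, then $h_A$ is bounded below
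and $|h_L|\le ch_A+O(1)$ for some $c>0$.

{\bf Definition:} A subset of $(X-D)(\bar K)$ is {\bf $S$-integral} if
$N_S(D,\cdot)$ is bounded on it.

This includes the sets which are integral in the usual sense. Theorem 1.1 is
therefore contained in the next statement.

{\bf Corollary 2.1:} {\it Under the hypotheses of Theorem 1.1, put
$D=D_1+\cdots+D_r$ and let $A$ be ample. There is $c>0$ such that
$$c\,h_A(P)\le N_S(D,P)+O(1)$$
for all $P\notin D$ of degree at most $\delta$.}

{\it Proof, assuming Theorem 1.2:} Choose a rational $c>0$ such that every
$D_j-2cA$ is ample, and put $L=D-2cA$. A set $J$ as in Theorem 1.2 omits at
least one index, so $L-D_J=\sum_{j\notin J}D_j-2cA$ is ample. With
$\varepsilon=c$ we get $m_S(D,P)\le h_D(P)-ch_A(P)+O(1)$. $\square$

{\bf Remark:} The bound $r>2\delta m$ is sharp for all $\delta$ and $m$. Let
$\varphi\in k(x)$ have $\delta$ simple zeros and $\delta$ simple poles on
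$\PP^1$, and take each of these $2\delta$ points $m$ times. Take $S$ large
enough that there is a nonconstant $u\in O_S^*$. The solutions of
$\varphi(P)=u^n$, $n\ge1$, form an $S$-integral set of points of degree at most
$\delta$ and of unbounded height.

\subsection{Growth}

For an entire function $f$, let $T(R,f)$ be the mean of $\log^+|f|$ on the
circle $|z|=R$.

{\bf Definition:} A nonconstant entire function $f$ has {\bf regular growth} if
the functions $z\mapsto\log^+|f(Rz)|/T(R,f)$ converge in $L^1_{\rm loc}(\C)$ as
$R\to\infty$.

This holds for polynomials, and for functions of completely regular growth in
the classical sense of B.~Ya.~Levin and Pfluger (see \cite{Aza}). In Section 5
we prove the following.

{\bf Theorem 2.2:} {\it Let $f_1,\ldots,f_r$ be entire functions of regular
growth. The Zariski closure of the image of $(f_1,\ldots,f_r)$ in $(\PP^1)^r$
contains a point with at least $r/2$ infinite coordinates.}

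{\it Proof of Theorem 1.3, assuming Theorem 2.2:} Let
$\Gamma\subset X\times(\PP^1)^r$ be the closure of the graph of
$(\varphi_1,\ldots,\varphi_r)$. Its image in $(\PP^1)^r$ is closed. If no
$\varphi_j\circ f$ is constant, Theorem 2.2 gives $(x,y)\in\Gamma$ with
$y_j=\infty$ for at least $r/2$ indices $j$. For these indices $x\in D_j$,
because $\varphi_j$ is regular off $D_j$. Hence $r\le2m$, a contradiction.
$\square$

The bound is again sharp: take $f(z)=e^z$ in $\PP^1$, and each of the points
$0$ and $\infty$ $m$ times.

\section{The two-sidedness criterion}

\subsection{Background}

We normalize $\ddc$ so that $\ddc\log|z|$ is the unit mass at $0$. Without
further indication, ``almost everywhere'' refers to Lebesgue measure. We write
$\bar\Delta(z,t)$ for a closed disc. We use the following standard facts; see
\cite[Ch.~2]{Mat} for (a) and \cite[Ch.~3]{Hor} for the potential theory.

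(a) Let $\tau$ be a positive Radon measure on an open subset of $\C$, and let
$c\in L^1_{\rm loc}(\tau)$. For $\tau$-almost every $z$ we have
$$\liminf_{t\to0}\frac{\tau(\bar\Delta(z,t))}{t^2}>0,\qquad
\lim_{t\to0}\frac1{\tau(\bar\Delta(z,t))}
\int_{\bar\Delta(z,t)}|c-c(z)|\,d\tau=0.$$
This is Besicovitch's differentiation theorem. The first assertion says that
the derivative of Lebesgue measure with respect to $\tau$ is finite
$\tau$-almost everywhere.

(b) If signed measures $\mu_n$ on a closed disc converge weakly to $\mu$, then
$\log|\cdot|*\mu_n\to\log|\cdot|*\mu$ in $L^1_{\rm loc}(\C)$. Likewise, on a
compact Riemann surface with a fixed area form, integrable functions $p_n$ of
mean zero for which $\ddc p_n$ has bounded total variation form a relatively
compact subset of $L^1$. Both facts hold because the logarithmic kernel and the
Green kernel depend continuously on the pole, as elements of $L^1_{\rm loc}$.

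(c) A sequence of harmonic functions on a disc which is locally uniformly
bounded below has a subsequence converging locally uniformly, either to a
harmonic function or to $+\infty$ (Harnack).

(d) A sequence of subharmonic functions on $\C$ which is locally uniformly
bounded above either tends to $-\infty$ locally uniformly, or has a subsequence
converging in $L^1_{\rm loc}$ to a subharmonic function. A sequence of
subharmonic functions converging in $L^1_{\rm loc}$ is locally uniformly
bounded above, and its means on each circle converge to those of the limit.

\subsection{The criterion}

{\bf Proposition 3.1:} {\it Let $\cK$ be a family of subsets of
$\{1,\ldots,r\}$ which is closed under taking subsets. Let $\tau$ be a positive
Radon measure on a Riemann surface. For $1\le j\le r$ let $u_j=a_j+p_j$, where
$a_j\in\R\cup\{+\infty\}$ is a constant, $p_j$ is locally integrable, and
$\ddc p_j=c_j\tau$ with $c_j\in L^1_{\rm loc}(\tau)$. Suppose that for almost
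every $z$,
$$u_j(z)\ge0\ \text{ for all } j,\qquad\{j:u_j(z)>0\}\in\cK.\eqno(1)$$
Then for $\tau$-almost every $z$, the set $\{j:c_j(z)>0\}$ is a union of two
members of $\cK$.}

{\it Proof:} The statement is local, so we work in $\C$. Fix a point $z$ at
which (a) holds for all the $c_j$, and put $J=\{j:c_j(z)>0\}$. We first rescale
at $z$, which makes the Laplacians proportional, and then find the two members
of $\cK$ in the limit.

{\it Step 1:} There are radii $t_n\to0$ such that
$$\tau(\bar\Delta(z,2t_n))\le8q_n,\qquad\text{where }
q_n=\tau(\bar\Delta(z,t_n))>0.$$
Otherwise $\tau(\bar\Delta(z,2^{-i}))=O(8^{-i})$, contrary to (a). Define
measures on $\bar\Delta(0,2)$ by $\tau_n(E)=\tau(z+t_nE)/q_n$. They have mass
at most $8$ and give mass $1$ to $\bar\Delta(0,1)$. After passing to a
subsequence they converge weakly to a measure $\tau_\infty$ with
$\tau_\infty(\bar\Delta(0,1))\ge1$. Let $\Delta$ be the open disc of radius $2$
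about $0$, and put $V=\log|\cdot|*\tau_\infty$. Then $\ddc V\ne0$ on $\Delta$.

For $j\in J$ and $\zeta\in\Delta$ put $w_{j,n}(\zeta)=u_j(z+t_n\zeta)/q_n$. If
$a_j=+\infty$, these functions are $+\infty$. Suppose that $a_j$ is finite, and
put $\mu_{j,n}=c_j(z+t_n\,\cdot)\,\tau_n$. By (a) and the choice of $t_n$, the
total variation of $\mu_{j,n}-c_j(z)\tau_n$ tends to $0$. Since
$\ddc w_{j,n}=\mu_{j,n}$ on $\Delta$, we have almost everywhere
$$w_{j,n}=\log|\cdot|*\mu_{j,n}+g_{j,n},$$
with $g_{j,n}$ harmonic on $\Delta$. By (b), the first term tends to $c_j(z)V$
in $L^1(\Delta)$. As $w_{j,n}\ge0$, the negative parts of the $g_{j,n}$ are
bounded in $L^1(\Delta)$. By the mean value property the $g_{j,n}$ are locally
uniformly bounded below, so (c) applies.

After passing to a further subsequence, $w_{j,n}$ therefore converges almost
everywhere to a function $W_j$, for each $j\in J$. Either $W_j=+\infty$, or
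$$W_j=c_j(z)(V-G_j)\quad\text{with $G_j$ harmonic on $\Delta$.}$$
Let $J_0$ be the set of indices of the second kind.

{\it Step 2:} Put $I(\zeta)=\{j\in J:W_j(\zeta)>0\}$. There is a set
$E\subset\Delta$ of full measure such that for $\zeta\in E$:
\begin{itemize}
\item $V(\zeta)$ is finite, $W_j(\zeta)\ge0$ for $j\in J$, and
$I(\zeta)\in\cK$;
\item if $j,l\in J_0$ and $G_j(\zeta)=G_l(\zeta)$, then $G_j=G_l$ on $\Delta$.
\end{itemize}
The first property follows from (1): for large $n$ we have $w_{j,n}(\zeta)>0$
for all $j\in I(\zeta)$. The second holds because the zero set of a nonzero
harmonic function has measure zero.

Pick $\zeta_1\in E$. If $I(\zeta_1)=J$ we are done. Otherwise every
$j\in J-I(\zeta_1)$ lies in $J_0$ and satisfies $G_j(\zeta_1)=V(\zeta_1)$. All
these $G_j$ are thus one and the same harmonic function $G$. We have $V\ge G$
on $E$, and equality cannot hold almost everywhere because $\ddc V\ne0$. Pick
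$\zeta_2\in E$ with $V(\zeta_2)>G(\zeta_2)$. Then
$J=I(\zeta_1)\cup I(\zeta_2)$. $\square$

\section{Proof of Theorem 1.2}

Let $\cK$ be the family of those $I\subset\{1,\ldots,r\}$ for which some set of
at most $\delta$ points of $X(\bar K)$ meets every $D_j$, $j\in I$. Call $J$
{\bf admissible} if it is a union of two members of $\cK$. These are the sets
$J$ in the statement.

We may take $\varepsilon$ rational, and it is enough to prove the inequality
with $2\varepsilon$ in place of $\varepsilon$. Put $L'=L+\varepsilon A$. For
admissible $J$, the $\mathbb{Q}$-divisor $L'-D_J$ is ample. Fix $N\ge1$ such
that $NL'$ is a divisor and all these $N(L'-D_J)$ are very ample. Choose a model
$\cX$ on which:
\begin{itemize}
\item each $D_j$ extends to an effective divisor $\cD_j$;
\item $NL'$ extends to a line bundle $\cL$;
\item for admissible $J$, the divisor $N(L'-D_J)$ extends to a line bundle
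$\cM_J$ which is the pull-back of $\mathcal{O}(1)$ by a morphism from $\cX$ to
a projective space over $k$.
\end{itemize}
We compute $h_{L'}$ with $\cL$, and $h_{D_j}$ and $\lambda_{D_j,s}$ with
$\cD_j$.

If $\bigcap_{j\in I}D_j$ is empty, then $\bigcap_{j\in I}\cD_j$ lies over a
finite subset of $B$. Enlarging $S$ only increases $m_S$, so we may assume that
$S$ contains all these finite subsets.

Suppose that the inequality fails. Then there are points $P_n$ outside the
$D_j$, all of the same degree $e\le\delta$, such that
$$\sum_jm_S(D_j,P_n)-h_{L'}(P_n)-\varepsilon h_A(P_n)\longrightarrow+\infty.$$
Since $m_S(D_j,\cdot)\le h_{D_j}$, we have $h_A(P_n)\to\infty$. Let $H_n$ be
the height of $P_n$ for an ample line bundle on $\cX$. It is comparable to
$h_A(P_n)$, so $H_n\to\infty$ and
$$\liminf_{n\to\infty}\frac1{H_n}\Bigl(\sum_jm_S(D_j,P_n)-h_{L'}(P_n)\Bigr)>0.
\eqno(2)$$

Let $\pi_n:C_n\to B$ and $\sigma_n:C_n\to\cX$ correspond to $P_n$. All these
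data are defined over a countable algebraically closed subfield of $k$, which
embeds in $\C$. Degrees, multiplicities and emptiness of intersections are
unchanged by extension of an algebraically closed ground field. So we assume
from now on that $k=\C$. We pass to subsequences freely.

\subsection{The limiting measures}

Every line bundle on $\cX$ has the form
$\phi^*\mathcal{O}(1)\otimes\psi^*\mathcal{O}(-1)$, with $\phi$ and $\psi$
morphisms to projective spaces, and so inherits a metric from the
Fubini--Study metrics. We metrize $\cL$ and the $\mathcal{O}(\cD_j)$ in this
way. We give $\cM_J$ the pull-back of the Fubini--Study metric, which is
semipositive. If $\cM$ is a tensor product of these bundles and their duals,
put
$$\nu_n(\cM)=\frac1{eH_n}\,\pi_{n*}\,c_1(\sigma_n^*\cM),$$
where $c_1$ is the curvature form. This is a signed measure on $B$, whose total
mass is the height of $P_n$ for $\cM$ divided by $H_n$. It is a difference of
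two positive measures of the same kind, so its total variation is bounded in
$n$.

Write $[s]$ for the unit mass at $s$. We may assume that the following weak
limits exist:
$$\nu_j=\lim\nu_n(\mathcal{O}(\cD_j)),\qquad\nu=\lim\frac1N\nu_n(\cL),\qquad
\beta_j=\lim\frac1{H_n}\sum_{s\notin S}\lambda_{D_j,s}(P_n)[s].$$
We may also assume that $m_{j,s}=\lim\lambda_{D_j,s}(P_n)/H_n$ exists for
$s\in S$. The measures $\beta_j$ are positive. Any of the limiting measures may
have atoms on $S$. Put
$$\theta_j=\nu_j-\beta_j\le\nu_j.$$
Since $B$ is compact, total masses pass to the limit. Thus
$\theta_j(B)=\sum_{s\in S}m_{j,s}$, and (2) becomes
$$\sum_j\theta_j(B)>\nu(B).\eqno(3)$$
We shall contradict this by proving that $\sum_j\theta_j\le\nu$ as measures.

The first lemma says that positivity on the generic fibre survives in the
limit, even at the bad fibres.

{\bf Lemma 4.1:} {\it If $J$ is admissible, then $\sum_{j\in J}\nu_j\le\nu$ on
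$B$.}

{\it Proof:} The line bundle
$\cM=\cL\otimes\mathcal{O}(-\sum_{j\in J}\cD_j)\otimes\cM_J^{-1}$ is trivial on
$X$. Let $w$ be a rational section which trivializes it there. Clearing
denominators on a finite affine cover, we find an effective divisor $E$ on $B$,
with canonical section $1_E$, such that $w\otimes1_E$ and $w^{-1}\otimes1_E$ are
regular on $\cX$. Give $\mathcal{O}(E)$ a smooth metric. By compactness,
$$\bigl|\log\|w\circ\sigma_n\|\bigr|\le-\log\|1_E\circ\pi_n\|+O(1),\qquad
-\pi_n^*E\le\sigma_n^*\operatorname{div}(w)\le\pi_n^*E,$$
where the $O(1)$ is independent of $n$.

For a function on $C_n$, let $\pi_{n*}$ denote summation over the fibres. It
commutes with $\ddc$, and the Poincar\'e--Lelong formula gives
$$\nu_n(\cM)=-\ddc\Bigl(\frac{\pi_{n*}\log\|w\circ\sigma_n\|}{eH_n}\Bigr)
+\frac{\pi_{n*}\sigma_n^*\operatorname{div}(w)}{eH_n}.$$
The function $\log\|1_E\|$ is integrable and $H_n\to\infty$, so both terms tend
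to $0$ as distributions. Hence
$N(\nu-\sum_{j\in J}\nu_j)=\lim\nu_n(\cM_J)\ge0$. $\square$

\subsection{The limiting potentials}

Let $1_j$ be a section of $\mathcal{O}(\cD_j)$ with divisor $\cD_j$, scaled so
that $\|1_j\|\le1$. Put
$$u_{j,n}=-\frac1{eH_n}\,\pi_{n*}\log\|1_j\circ\sigma_n\|\ge0.$$
By the Poincar\'e--Lelong formula,
$$\ddc u_{j,n}=\nu_n(\mathcal{O}(\cD_j))
-\frac1{H_n}\sum_{s\in B}\lambda_{D_j,s}(P_n)[s],$$
and this has bounded total variation. Let $a_{j,n}\ge0$ be the mean of
$u_{j,n}$ on $B$. We may assume that $a_{j,n}\to a_j\in[0,+\infty]$. By (b), we
may assume that $u_{j,n}-a_{j,n}$ converges to a function $p_j$ in $L^1(B)$ and
almost everywhere. Then $u_{j,n}$ converges almost everywhere to
$u_j=a_j+p_j\ge0$, and
$$\theta_j=\ddc p_j+\sum_{s\in S}m_{j,s}[s].\eqno(4)$$

{\bf Lemma 4.2:} {\it For almost every $z\in B$ we have
$\{j:u_j(z)>0\}\in\cK$. In particular $\{j:a_j=+\infty\}\in\cK$.}

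{\it Proof:} Take $z\notin S$ which is not a branch point of any $\pi_n$, and at
which $u_{j,n}(z)\to u_j(z)$ for all $j$. The set $\pi_n^{-1}(z)$ has $e$
points. Along a subsequence depending on $z$, their images under $\sigma_n$
converge to points $x_1,\ldots,x_e$ of the compact fibre $\cX_z$. If $\cD_j$
contains none of the $x_i$, then $H_nu_{j,n}(z)$ is bounded along this
subsequence, so $u_j(z)=0$. Thus $\{j:u_j(z)>0\}$ is contained in the union of
the $e$ sets $I_i=\{j:x_i\in\cD_j\}$. Since $z\notin S$, the divisors $D_j$
with $j\in I_i$ have a common point in $X(\bar K)$. $\square$

{\bf Lemma 4.3:} {\it For every $s\in S$, the set $\{j:\theta_j(\{s\})>0\}$ is
admissible.}

{\it Proof:} By (4), if $\theta_j(\{s\})>0$ then $m_{j,s}>0$ or
$(\ddc p_j)(\{s\})>0$. We show that each of these two conditions defines a
member of $\cK$.

Let $t$ be a local parameter at $s$. There is an integer $b$ such that $t^b$
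vanishes on the scheme $\bigcap_{j\in I}\cD_j$ near the fibre $\cX_s$, whenever
$\bigcap_{j\in I}D_j$ is empty. For such an $I$ and any $c\in\pi_n^{-1}(s)$ we
get
$$\min_{j\in I}\ord_c\sigma_n^*\cD_j\le b\,\ord_c(t\circ\pi_n)\le b\delta.$$
So for each $c$, the divisors $D_j$ with $\ord_c\sigma_n^*\cD_j>b\delta$ have a
common point. There are at most $e$ points $c$ above $s$, and therefore
$\{j:\lambda_{D_j,s}(P_n)>b\delta\}\in\cK$. For large $n$ this set contains
$\{j:m_{j,s}>0\}$.

Now suppose that $(\ddc p_j)(\{s\})=\alpha>0$. By Jensen's formula, the mean of
$p_j$ on the circle $|t|=R$ is $(\alpha+o(1))\log R$ as $R\to0$, and so tends
to $-\infty$. As $a_j+p_j\ge0$ almost everywhere, this forces $a_j=+\infty$. By
Lemma 4.2 these indices form a member of $\cK$. $\square$

\subsection{Conclusion}

Put $\tau=|\nu|+\sum_j(|\nu_j|+\beta_j)+\sum_{s\in S}[s]$, and denote densities
with respect to $\tau$ by a prime. Let $J(z)=\{j:\theta_j'(z)>0\}$.

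On $B-S$ we have $\theta_j=\ddc p_j$. By Lemma 4.2 and Proposition 3.1, the set
$J(z)$ is admissible for $\tau$-almost every $z\in B-S$. By Lemma 4.3 it is
also admissible for $z\in S$. Apply Lemma 4.1 to each of the finitely many
admissible sets. For $\tau$-almost every $z\in B$ we obtain
$$\sum_{j=1}^r\theta_j'(z)\le\sum_{j\in J(z)}\theta_j'(z)
\le\sum_{j\in J(z)}\nu_j'(z)\le\nu'(z).$$
Integrating against $\tau$ contradicts (3). This proves Theorem 1.2, and with
it Corollary 2.1 and Theorem 1.1. $\square$

\section{Entire curves}

Here the two sides are the edges of a sector. The sector is wide enough that a
nonzero function cannot decay rapidly throughout it. It is also narrow enough
that any $f_j$ which grows inside it grows along one of its edges.

\subsection{Preliminaries}

The next two lemmas are forms of classical properties of the
Phragm\'en--Lindel\"of indicator (see \cite{Aza}).

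{\bf Lemma 5.1:} {\it Let $f$ have regular growth, and let $u$ be the
subharmonic limit in the definition. Then $\log T(R,f)/\log R$ tends to a real
number $\rho\ge0$. If $\rho=0$, then $u=1$. If $\rho>0$, then
$u(te^{i\theta})=t^\rho h(\theta)$, where $h\ge0$ is continuous and not
identically zero, and each component of $\{\theta\in\R:h(\theta)>0\}$ has
length at least $\pi/\rho$.}

{\it Proof:} By (d), $T(tR,f)/T(R,f)$ tends to the mean $M(t)$ of $u$ on
$|z|=t$. The function $M$ is nondecreasing and multiplicative, and $M(1)=1$.
Hence $M(t)=t^\rho$ for some $\rho\ge0$. This gives the first assertion and the
identity $u(tz)=t^\rho u(z)$.

If $\rho=0$, then $u$ is subharmonic and bounded above, hence constant. If
$\rho>0$, subharmonicity gives $h''+\rho^2h\ge0$ as distributions, so $h$ is
Lipschitz. Let $(a,b)$ be a bounded component of $\{h>0\}$ and put
$\gamma=\pi/(b-a)$. As $h(a)=h(b)=0$, integration by parts gives
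$$0\le\int_a^b(h''+\rho^2h)\sin\gamma(\theta-a)\,d\theta
=(\rho^2-\gamma^2)\int_a^bh\sin\gamma(\theta-a)\,d\theta.$$
Thus $\gamma\le\rho$. $\square$

{\bf Lemma 5.2:} {\it Let $\rho>0$. Let $v$ be subharmonic on $\C$, with
$v(z)\le C|z|^\rho$ and with nonnegative mean on every circle about $0$.
Suppose that $v\le0$ on $\Sigma=\{te^{i\theta}:t>0,\ \alpha<\theta<\beta\}$,
where $\beta-\alpha>\pi/\rho$. Then $v=0$ on $\Sigma$.}

{\it Proof:} The function $\psi(x,\theta)=-v(e^{x+i\theta})$ is nonnegative and
superharmonic on the strip $\alpha<\theta<\beta$. On each circle about $0$ the
mean of $v^-$ is at most that of $v^+$, so
$$\int_\alpha^\beta\psi(x,\theta)\,d\theta=O(e^{\rho x}).\eqno(5)$$
Suppose that $\psi$ is not identically zero, so that it is everywhere positive.
Choose $\alpha<a<b<\beta$ with $\gamma=\pi/(b-a)<\rho$. By lower
semicontinuity, $\psi\ge c>0$ on $\{0\}\times[a,b]$. The minimum principle on
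the half-strip $x<0$, $a<\theta<b$ then gives
$\psi(x,\theta)\ge ce^{\gamma x}\sin\gamma(\theta-a)$ there. This contradicts
(5) as $x\to-\infty$. $\square$

\subsection{Proof of Theorem 2.2}

We use induction on $r$, the case $r=0$ being trivial. Let $X$ be the Zariski
closure in the statement. For $J\subset\{1,\ldots,r\}$ let $X_J$ be its
projection to $(\PP^1)^J$. This is the Zariski closure of the image of
$f_J=(f_j)_{j\in J}$; it is a point if $J$ is empty.

{\it Step 1: choice of a sector.} Put $H_n=\max_jT(R_n,f_j)$, where
$R_n\to\infty$ is chosen so that each ratio $T(R_n,f_j)/H_n$ converges. Then
$H_n\to\infty$, and $\log^+|f_j(R_nz)|/H_n$ converges in $L^1_{\rm loc}$ to a
function $u_j$, which is a nonnegative multiple of the function in Lemma 5.1.
The $u_j$ are not all zero. The nonzero ones have a common exponent $\rho$,
namely $\lim\log H_n/\log R_n$.

If $\rho=0$, the $u_j$ are constants. In this case put $\Sigma=\C$, let $J$ be
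the set of $j$ with $u_j=0$, and let $I$ be its complement.

If $\rho>0$, write $u_j=t^\rho h_j(\theta)$. By Lemma 5.1, the endpoints of the
components of the sets $\{h_j>0\}$ form a locally finite subset of $\R$. Choose
$\alpha$ and $\eta>0$ such that $[\alpha,\alpha+\eta]$ contains no endpoint and
$h_j(\alpha)>0$ for some $j$. Put $\beta=\alpha+\eta+\pi/\rho$, and let $\Sigma$
be the corresponding sector. Let $J$ be the set of $j$ with $u_j=0$ on
$\Sigma$. It is a proper subset of $\{1,\ldots,r\}$.

For $j\notin J$, some component $(a,b)$ of $\{h_j>0\}$ meets $(\alpha,\beta)$.
If $a<\alpha$, it contains $\alpha$. Otherwise $a>\alpha+\eta$, so
$b\ge a+\pi/\rho>\beta$ and it contains $\beta$. Hence at one of the two angles
$\alpha$ and $\beta$, at least half of the $h_j$ with $j\notin J$ are positive.
Let $I$ be the set of these indices.

In both cases $I$ is nonempty and disjoint from $J$, we have
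$\#I\ge(r-\#J)/2$, and
$$u_j=0\text{ on }\Sigma\text{ for }j\in J,\qquad
\min_{i\in I}u_i>0\text{ on a nonempty open subset of }\Sigma.\eqno(6)$$

{\it Step 2: polynomials in $f_J$ do not decay on $\Sigma$.} Let $G$ be a
polynomial such that $g=G(f_J)$ is not identically zero, and put
$v_n(z)=\log|g(R_nz)|/H_n$. We claim that $v_n\to0$ in $L^1_{\rm loc}(\Sigma)$.

If $G$ has degree at most $N$ in each variable, then
$\log|g|\le N\sum_{j\in J}\log^+|f_j|+O(1)$. So the $v_n$ are locally uniformly
bounded above. The mean of $\log|g|$ on a circle about $0$ is nondecreasing in
the radius, so the mean of $v_n$ on any fixed such circle is at least $-o(1)$.
By (d), every subsequence has a further subsequence converging to a subharmonic
function $v$. This function has nonnegative circle means and satisfies
$v\le N\sum_{j\in J}u_j$. If $\rho=0$, then $v\le0$ on $\C$, so $v=0$. If
$\rho>0$, then $v=0$ on $\Sigma$ by Lemma 5.2. This proves the claim.

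{\it Step 3: lifting a point.} Let
$Z=\{x\in X:x_i=\infty\text{ for all }i\in I\}$. We claim that $Z$ maps onto
$X_J$. Otherwise its image is a proper closed subset of $X_J$. There is then a
section $G$ of some $\mathcal{O}(N,\ldots,N)$ on $(\PP^1)^J$ which vanishes on
that image but not on $X_J$. By the Nullstellensatz, a power $G^q$ lies locally
on $X$ in the ideal generated by the equations of the divisors
$\{x_i=\infty\}$, $i\in I$. By compactness of $X$ we get, with
$g=G(f_J)\not\equiv0$,
$$\min_{i\in I}\log^+|f_i|\le-q\log|g|+qN\sum_{j\in J}\log^+|f_j|+O(1)$$
on $\C$. Evaluate at $R_nz$, divide by $H_n$ and use Step 2. This gives
$\min_{i\in I}u_i\le0$ almost everywhere on $\Sigma$, contrary to (6).

By induction, $X_J$ contains a point with at least $\#J/2$ infinite
coordinates. A point of $Z$ above it has at least $\#J/2+\#I\ge r/2$ infinite
coordinates. $\square$

\end{document}
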